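\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\para}[1]{\medskip\noindent{\bf #1}}
\newcommand{\case}[1]{\smallskip\noindent{\it #1}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\lf}{\mathrm{left}}
\newcommand{\rt}{\mathrm{right}}
\newcommand{\tp}{\mathrm{top}}
\newcommand{\bt}{\mathrm{bot}}
\newcommand{\Row}{\mathrm{Row}}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\Down}{\mathrm{Down}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title{\bf An Upper Bound of 10/7 on the Approximability\\ of 3D Strip Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}
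\maketitle

\begin{abstract}
In 3D strip packing, boxes with sides at most 1 must be placed, without
rotation, over a unit square so that the packing is as low as possible. We
prove the following for every fixed $\eps>0$: i) the problem has a
deterministic polynomial-time algorithm with asymptotic worst-case ratio
$10/7+\eps$, where the best earlier ratio was $3/2+\eps$, due to Jansen and
Pr\"adel; ii) the same method lowers the asymptotic ratio for 2D bin packing
from $1.405\ldots+\eps$ to $1.356\ldots+\eps$, and the ratio for 3D bin
packing from $2.536\ldots+\eps$ to $2.415\ldots+\eps$.
\end{abstract}

\section{Introduction}

A packing problem with only a constant number of item sizes can usually be
solved almost optimally by linear programming. In one dimension, {\em linear
grouping} \cite{VL81} reduces the general case to this one at almost no cost:
the items are sorted, and each group moves into the space of the next larger
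group. The bases of boxes cannot be sorted in this way, because a longer base
may be narrower. The question is then how much it costs to round both sides
of the bases.

Earlier algorithms round one side to fixed values and group the other. Han,
Iwama and Zhang \cite{HIZ06} (see also \cite{BHISZ13}) use the harmonic values
$1,\frac12,\frac13,\dots$ and obtain the ratio $T_\infty=1.691\ldots$ for 3D
Strip Packing (3SP). Jansen and Pr\"adel \cite{JP16,JP14} make room for a fine
grid by moving the items that meet a thin strip into additional space, and
obtain $3/2$.

\para{Our contribution.} We reduce the cost of rounding to $10/7=1.428\ldots$.
This improves the bound for 3SP, and also the bounds for 2D and 3D Bin Packing
(2BP and 3BP). In the table, $\eps$ is omitted.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
 & 3SP & 2BP & 3BP\\ \hline
earlier & $3/2$ \cite{JP14} & $1+\ln(3/2)$ \cite{BK14} & $3T_\infty/2$ \cite{KKR25}\\ \hline
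this paper & $10/7$ & $1+\ln(10/7)$ & $10T_\infty/7$\\ \hline
\end{tabular}
\end{center}

The idea is to group whole cross-sections of an optimal packing instead of
single items. By Ramsey's theorem, almost all cross-sections can be arranged
into a constant number of sequences of groups, along which every relevant sum
of sides is monotone. We then build new cross-sections in which each position
takes its items from a different group. Both sides of an item can now be
rounded up to the maxima of its group. This works only after some positions
are dropped, and the main part of the proof shows that it suffices to drop a
fraction $3/10$, whatever weights the positions have.

Several ingredients are borrowed. The cutting of an optimal packing into
layers is as in \cite{HIZ06}, and removing items to create slack is the idea
of \cite{JP16}. Lemma~\ref{lem:slots} is a variant of structural results in
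\cite{BCJPS09,KS21}. Lemma~\ref{lem:hom} follows the same-type lemma of
B\'ar\'any and Valtr \cite{BV98}; see \cite{BM14} for related uses of Ramsey's
theorem. The step to 2BP is the Round-and-Approx method of \cite{BCS09,BK14},
and the step to 3BP follows \cite{KKR25}.

\para{Previous results.} For 3SP, the asymptotic ratio fell from $3.25$
\cite{LC90}, through several intermediate values, to $2+\eps$ \cite{JS06},
$T_\infty+\eps$ \cite{HIZ06,BHISZ13} and $3/2+\eps$ \cite{JP14}.

For 2BP, Caprara \cite{Cap08} obtained $T_\infty+\eps$. This was followed by
$1+\ln T_\infty+\eps$ \cite{BCS09}, $3/2+\eps$ \cite{JP16} and
$1+\ln(3/2)+\eps$ \cite{BK14}, which the recent paper \cite{KKRSV26} still
lists as the best bound. Unless P${}={}$NP, 2BP has no asymptotic
approximation scheme \cite{BCKS06}, and the same then holds for 3SP and 3BP.

For 3BP, Kar, Khan and Rau \cite{KKR25} improved Caprara's ratio
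$T_\infty^2+\eps$ \cite{Cap08} to $3T_\infty/2+\eps$.

\section{Problems and Notations}

The input is a list $I$ of boxes. A box $R$ has length $l(R)$, width $w(R)$
and height $h(R)$ in $(0,1]$, base area $\area(R)$ and volume $\vol(R)$. All
packings are axis-parallel, have disjoint interiors and use no rotations. In
3SP we minimize the height of a packing over the unit square, and $\OPT(I)$
denotes the minimum. In 3BP we minimize the number of unit cubes used, and 2BP
is the same problem for rectangles and unit squares. An algorithm has {\em
asymptotic worst-case ratio} at most $r$ if its cost is at most $r+o(1)$ times
the optimum as the optimum tends to infinity.

In the plane, lengths are horizontal and widths are vertical. The coordinates
of the edges of a rectangle $i$ are $\lf(i),\rt(i),\bt(i),\tp(i)$. Two
rectangles {\em touch} if they have a common point, possibly just a corner. We
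put $\rho=10/7$ and fix $\eps\le1/10$ with $1/\eps$ an integer. Constants in
$O(\cdot)$ are absolute, and those in $O_\eps(\cdot)$ may depend on $\eps$.

\section{Basic tools}

\para{Packing by volume.} We use two known polynomial-time procedures.

\begin{lemma}\label{lem:vol}
(a) {\rm\cite{CGJT80}} Let $a,b\ge\mu$. Next Fit Decreasing Height packs any
rectangles with sides at most $\mu$ and total area at most $(a-\mu)(b-\mu)$
into an $a\times b$ rectangle.
(b) {\rm\cite{LC90}} Any list of boxes of total volume $v$ can be packed into
the strip within height $4v+8$.
\end{lemma}

\para{Slots and patterns.} Let $0<\delta\le\eps$ with $1/\delta$ an integer. A
side of a base is {\em short} if it is at most $\delta$. A box is {\em big} if
neither side is short, {\em long} if only its width is short, {\em wide} if
only its length is short, and {\em small} if both are.

A {\em slot} is a rectangle labelled with one of these four classes. A slot
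$s$ {\em accepts} a box $R$ of its class if each side of the base that is not
short is at most the corresponding side of $s$. The {\em rate} $r(s,R)$ is
then
\[
1,\qquad w(s)/w(R),\qquad l(s)/l(R),\qquad \area(s)/\area(R)
\]
for a big, long, wide or small box, respectively. If $s$ does not accept $R$,
the rate is 0. Enlarging a slot never decreases a rate, and
$r(s,R)\area(R)\le\area(s)$.

Given an integer $n_0$, put $\gamma=\eps\delta/n_0$. A {\em pattern} is a
collection of at most $n_0$ slots that can be packed into the unit square,
where every side is at least $\gamma$ and is a multiple of $\gamma$ or a side
of an input box. A {\em fractional packing} consists of finitely many patterns
$\pi$ with heights $x_\pi\ge0$, and numbers $z_{s,R}\ge0$ with
$\sum_Rz_{s,R}\le x_\pi$ for each slot $s$ of $\pi$. It {\em supplies} the
amount $\sum_sr(s,R)z_{s,R}$ to $R$. Its {\em height} is $\sum_\pi x_\pi$ and
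its {\em deficit} is
\[
\sum_{R\in I}\area(R)\max\Bigl\{0,\ h(R)-\sum_sr(s,R)z_{s,R}\Bigr\}.
\]

\begin{lemma}\label{lem:slots}
There is $n_0=n_0(\eps,\delta)$ such that every input $I$ has a fractional
packing of height $\OPT(I)$ and deficit at most $4\eps\OPT(I)$.
\end{lemma}

The proof is in the appendix. The lemma gives no bound on the number of
patterns.

\para{Rows and columns.} Every packing of rectangles has a {\em sequence pair}
\cite{MFNK96}. We use this in the following form. There are two partial
orders, $\prec$ and {\em below}, such that any two distinct rectangles are
comparable in exactly one of them, $i\prec j$ implies $\rt(i)\le\lf(j)$, and
$i$ below $j$ implies $\tp(i)\le\bt(j)$. A {\em drawing} $P$ is a packing of
rectangles, called its {\em items}, into the unit square, together with two
such orders. A {\em chain} is a set that is totally ordered by one of them.
The sets $\cL,\cR,\cT,\cB$ of items touching the left, right, top and bottom
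wall are chains.

Two touching items are joined by a {\em horizontal link} if they are
$\prec$-comparable, and by a {\em vertical link} otherwise. A {\em horizontal
path} is a $\prec$-increasing sequence in which consecutive items touch. A
{\em row} is a horizontal path from $\cL$ to $\cR$. Its lengths add up to
exactly 1, only its first item is in $\cL$, and only its last item is in
$\cR$. {\em Columns} are defined in the same way and are listed from top to
bottom. Rows and columns of exactly two items are {\em 2-rows} and {\em
2-columns}. If an item $i$ is not in a column $V$, then $V$ stays on one side
of $i$ throughout the vertical range of $i$, since $v\prec i\prec v'$ is
impossible for $v,v'\in V$. All statements have symmetric versions under
reflections of the square, including those that exchange rows and columns.

\begin{lemma}\label{lem:perturb}
For every drawing $P$ there is $\eta(P)>0$ with the following property. Let
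$Q\subseteq P$, and change each side of each item of $Q$ by at most $\eta(P)$.
If all rows contained in $Q$ now have total length at most 1, and all columns
contained in $Q$ have total width at most 1, then the changed items can be
packed into the unit square.
\end{lemma}
\begin{proof}
Let $n=|P|$, write $\eta=\eta(P)$, and let $e_i$ be the change in the length
of $i$. Move the left edge of $i$ to the right by the maximum $d_i$ of
$b+e_{i_1}+\dots+e_{i_{k-1}}$ over all horizontal paths $i_1,\dots,i_k=i$ in
$Q$, where $b=0$ if $i_1\in\cL$ and $b=-n\eta$ otherwise. Then
$d_j\ge d_i+e_i$ for each link $i\prec j$, and $d_i\ge0$ on $\cL$. Also
$d_i+e_i\le0$ on $\cR$, since the changes along a row have sum at most 0. Do
the same vertically. This takes care of items that touch each other or a wall.
No edge moves by more than $(2n+1)\eta$, so for small $\eta$ there is no other
overlap.
\end{proof}

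\begin{lemma}\label{lem:uncross}
Given columns $V,V'$, take at each vertical coordinate the left one of their
two items. The items taken form a column $V\wedge V'$. The right ones form a
column $V\vee V'$. Each item occurs as often in these two columns as in $V$
and $V'$.
\end{lemma}
\begin{proof}
An item of just one column is the left one in all of its vertical range or in
none of it. This gives the last claim, and shows that the vertical ranges in
$V\wedge V'$ partition $[0,1]$. Let $u$ be followed by $v$ in $V\wedge V'$. If
both lie in $V$ or both in $V'$, they are vertically linked. Otherwise, say
$u\in V\setminus V'$ and $v\in V'\setminus V$. Let $v'$ follow $u$ in $V$ and
let $u'$ precede $v$ in $V'$. Then $u\prec u'$ and $v\prec v'$, so
\[
\lf(v')\le\rt(u)\le\lf(u')\le\rt(v)\le\lf(v').
\]
Hence $\rt(u)=\rt(v)$, and $u,v$ share a horizontal segment. The proof for
$V\vee V'$ is symmetric.
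\end{proof}

\begin{lemma}\label{lem:cross}
Suppose that a column $V$ avoids a 2-row $(X,Y)$. Then $X$ and $Y$ meet in a
single point $p$ and occupy opposite quadrants at $p$. The other two quadrants
are occupied by two vertically linked items of $V$.
\end{lemma}
\begin{proof}
Let $a=\rt(X)=\lf(Y)$. The column lies in $x\ge a$ over the vertical range of
$X$, and in $x\le a$ over that of $Y$. So these ranges have just one common
point $c$. The items of $V$ immediately above and below level $c$ lie on
opposite sides of $x=a$ and touch. Thus both have the corner $p=(a,c)$.
\end{proof}

\para{Homogeneous sets.} A {\em test} on vectors
$v_1,\dots,v_m\in\mathbb R^{2n}$, where $m\le n+1$, is an inequality
$\sum_a\langle c_a,v_a\rangle\le c_0$ with $c_1,\dots,c_m\in\{-1,0,1\}^{2n}$
and $c_0\in\{0,1\}$. Let $Z$ be a finite union of bounded intervals and
$v:Z\to\mathbb R^{2n}$ a step function. Subsets $Z_1,\dots,Z_K$ are {\em
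homogeneous} if each test has the same outcome on $v(z_1),\dots,v(z_m)$ for
all $j_1<\dots<j_m$ and all $z_a\in Z_{j_a}$.

\begin{lemma}\label{lem:hom}
There is $\theta=\theta(n,K)>0$ such that $Z$ always contains $K$ disjoint
homogeneous sets, each a finite union of intervals of total measure
$\theta|Z|$.
\end{lemma}
\begin{proof}
Divide $Z$ into $K'$ parts of equal measure. Consider one test and one
increasing $m$-tuple of parts, and take a median of $\langle c_a,v\rangle$ on
the $a$-th part. If the medians have sum at most $c_0$, keep the lower half of
each of these parts, and otherwise the upper half. The test is now constant on
this tuple. Repeat for all tests and tuples. Each part retains a fraction that
is bounded below in terms of $n$ and $K'$. Colour each tuple with the outcomes
of its tests. For large $K'=K'(n,K)$, Ramsey's theorem, applied for
$m=1,\dots,n+1$, gives $K$ homogeneous parts. Trim them to the same measure.
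\end{proof}

\section{A new upper bound for 3D strip packing}

Our algorithm is named 3D Pattern Strip Packing (3PSP).

\subsection{Algorithm 3PSP}

For a threshold $\delta$, take $n_0$ from Lemma~\ref{lem:slots} and put
$\mu(\delta)=\eps\gamma$. The constant $M=M(\eps,\delta)$ comes from
Lemma~\ref{lem:few} below.

\begin{enumerate}
\item Let $\delta_1=\eps$ and $\delta_{j+1}=\mu(\delta_j)$. Choose
$\delta\in\{\delta_1,\dots,\delta_{2/\eps}\}$ so that the boxes with length or
width in $(\mu(\delta),\delta]$ have volume at most $\eps\vol(I)$. This is
possible because each box is counted for at most two thresholds. Call these
boxes {\em medium}.

\item For every list of at most $M$ patterns, solve the following linear
program. It has a variable $\xi_{s,R}$ whenever $s$ accepts $R$ and $R$ is not
medium.
\begin{equation}\label{eq:lp}
\begin{array}{lll}
\min & \sum_\pi x_\pi+8\sum_Ru_R\vol(R)\\[2pt]
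\text{s.t.} & u_R+\sum_s\xi_{s,R}=1 & \text{for each box }R,\\[2pt]
 & \sum_R\xi_{s,R}\,h(R)/r(s,R)\le x_\pi & \text{for each slot $s$ of each }\pi,\\[2pt]
 & x,\xi,u\ge0.
\end{array}
\end{equation}
Let $\lin(I)$ be the least value found, and take a basic solution attaining it.

\item Assign $R$ to $s$ if $\xi_{s,R}=1$. Sort the boxes of each slot by
non-increasing height and divide them, in this order, into {\em levels}. In a
big slot, each box is a level. In any other slot, a level takes boxes as long
as $\sum1/r(s,R)\le1-2\eps$. Stack the levels over their slot, and stack the
patterns on top of one another.

\item Pack the unassigned boxes on top by Lemma~\ref{lem:vol}(b).
\end{enumerate}

A side of a slot has $O_\eps(|I|)$ possible values, and we can check whether
at most $n_0$ slots fit into the square by trying all sequence pairs. So the
running time is polynomial for fixed $\eps$.

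\subsection{Analysis of the algorithm}

\begin{theorem}\label{thm:main}
Algorithm 3PSP packs every list $I$ within height
$\bigl(\frac{10}{7}+O(\eps)\bigr)\OPT(I)+O_\eps(1)$.
\end{theorem}

We compare both the output and the optimum with $\lin(I)$. The first
comparison is routine.

\begin{lemma}\label{lem:levels}
The bases of each level fit into their slot. The levels of a slot of $\pi$
have total height at most $x_\pi/(1-3\eps)+1$. The unassigned boxes have
volume at most $\sum_Ru_R\vol(R)+Mn_0$. Consequently the output has height at
most $\lin(I)/(1-3\eps)+O_\eps(1)$.
\end{lemma}
\begin{proof}
The first two claims are clear for a big slot. In the other slots, short sides
are at most $\eps\gamma$, so $1/r(s,R)\le\eps$. Long or wide bases of a level
fit side by side, and small ones fit by Lemma~\ref{lem:vol}(a). Every level
but the last has $\sum1/r(s,R)>1-3\eps$, and its boxes are at least as high as
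the next level. The slot constraint now gives the height bound. Finally, a
basic solution has at most $|I|+Mn_0$ positive variables, so at most $Mn_0$
boxes have more than one.
\end{proof}

For the second comparison we must reduce the number of patterns in
Lemma~\ref{lem:slots}. Fix a drawing $P$ with $n$ items and let $K\ge3n$.
Suppose that item $i$ has a length $l_i(j)$ and a width $w_i(j)$ at each {\em
time} $j=1,\dots,K$, and that:
\begin{itemize}
\item[(H1)] at each time, every row of $P$ has total length at most 1 and
every column has total width at most 1;
\item[(H2)] each test has the same outcome on the vectors
$(l_i(j),w_i(j))_{i\in P}$ for all increasing tuples of times.
\end{itemize}
A {\em timing} of $Q\subseteq P$ is a map $t:Q\to\{1,\dots,K\}$. It is {\em
valid} if $\sum l_i(t(i))\le1$ on every row contained in $Q$ and
$\sum w_i(t(i))\le1$ on every column contained in $Q$. By (H2), each of these
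inequalities depends only on the {\em order type} of the times on that row or
column, that is, on which of them are smaller, equal or larger. We call $Q$
{\em separable} if it has a valid injective timing. The next lemma is the core
of the paper, and is proved in Section~\ref{sec:game}.

\begin{lemma}\label{lem:key}
For any weights $\omega:P\to\mathbb R_{\ge0}$ there is a separable set $Q$
with $\omega(Q)\ge\frac7{10}\,\omega(P)$.
\end{lemma}

\begin{lemma}\label{lem:few}
There is $M=M(\eps,\delta)$ such that any fractional packing of height $H$ and
deficit $d$ can be replaced by one with at most $M$ patterns, height at most
$(1+\eps)\rho H$, and deficit at most $d+\eps H$.
\end{lemma}
\begin{proof}
Fix a number $n\le n_0$ of slots, their labels and the two orders. The
drawings with these data and with all sides at least $\gamma$ form a compact
set. For each such drawing $P$, consider the neighbourhood of drawings whose
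sides differ from those of $P$ by less than $\eta(P)$. Finitely many of these
neighbourhoods cover the set. We can therefore divide all patterns into
families, each within one neighbourhood, whose number depends only on $n_0$
and $\gamma$. It suffices to treat one family. Let $P$ be its centre, and let
$H$ now denote its total height.

Lay the patterns along an interval of length $H$, giving length $x_\pi$ to
$\pi$ and spreading its numbers $z_{s,R}$ evenly. Let $v(z)$ be the vector of
sides of the pattern at the point $z$, and put $K=3n/\eps$. While more than
$\eps H$ of the interval remains, remove $K$ homogeneous sets by
Lemma~\ref{lem:hom}. There are at most $1/(\eps\theta)$ rounds. Discarding the
remainder adds at most $\eps H$ to the deficit, because
$r(s,R)\area(R)\le\area(s)$.

Let $Z_1,\dots,Z_K$ be the sets of one round, each of measure $\nu$. One point
from each set gives a sequence satisfying (H2). It also satisfies (H1), since
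rows and columns of $P$ are chains in every drawing of the family. By
Lemma~\ref{lem:key} and linear programming duality, there are numbers
$\lambda_Q\ge0$, indexed by the separable sets, with
\[
\sum_Q\lambda_Q\le\rho,\qquad \sum_{Q\ni i}\lambda_Q\ge1\quad(i\in P).
\]
For each separable $Q$, take a valid injective timing $t$ with values
$1,\dots,|Q|$. For each shift $e=1-n,\dots,K-1$, create a pattern of height
$\lambda_Q\nu$ as follows. For every $i\in Q$ with $j=t(i)+e\in\{1,\dots,K\}$,
it has a {\em copy of $(i,j)$}. This is a slot with the label of $i$, whose
length is the largest length of slot $i$ on $Z_j$ and whose width is the
largest width of slot $i$ on $Z_j$.

These slots fit into the square. Indeed, the items of a row use different sets
$Z_j$. In each of these sets, choose a point where the length in question is
largest. By homogeneity, the chosen lengths satisfy the same inequality as
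under $t$, so their sum is at most 1. The same holds for columns, and
Lemma~\ref{lem:perturb} applies.

The copies of $(i,j)$ have total height $\sum_{Q\ni i}\lambda_Q\nu\ge\nu$. So
they can take over the whole content of slot $i$ on $Z_j$, at rates that are
no smaller. The round thus replaces height $K\nu$ by at most $2^n(K+n)$
patterns of total height at most $(K+n)\rho\nu\le(1+\eps)\rho K\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:slots} and~\ref{lem:few} give a fractional packing with at
most $M$ patterns, height at most $(1+\eps)\rho\OPT(I)$ and deficit at most
$5\eps\OPT(I)$. Decrease the $z_{s,R}$ so that medium boxes receive nothing
and no box receives more than its height. Then $\xi_{s,R}=r(s,R)z_{s,R}/h(R)$
defines a solution of (\ref{eq:lp}) with $\sum u_R\vol(R)\le6\eps\OPT(I)$.
Hence
\begin{equation}\label{eq:lin}
\lin(I)\le\bigl((1+\eps)\rho+48\eps\bigr)\OPT(I),
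\end{equation}
and Lemma~\ref{lem:levels} completes the proof.
\end{proof}

\subsection{Finding a heavy separable set}\label{sec:game}

We prove Lemma~\ref{lem:key} by means of a one-player game on the weighted
drawing $P$. In a position, some items are deleted and the others are
partitioned into {\em blocks}. A row, column or path is {\em live} if it has
no deleted item. A play starts with the single block $P$ and ends when all
blocks are singletons. There are four moves. Each may also be used with the
horizontal and vertical directions exchanged.
\begin{description}
\item[Delete] an item $i$, at cost $\omega(i)$.
\item[Peel] an item that shares no live row with another item of its block. It
becomes a block by itself, at no cost.
\item[Split] a block $Q$ at an item $X\notin Q$ that lies on every live row
meeting $Q$ and is $\prec$-comparable with all of $Q$. The new blocks are
$\{i\in Q:i\prec X\}$ and $\{i\in Q:X\prec i\}$, at no cost.
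\item[Halve] a block $Q$, sparing a vertical chain $C\subseteq Q$. All items
of $Q$ become singleton blocks, at cost $\frac12\omega(Q\setminus C)$.
\end{description}

\begin{lemma}\label{lem:sound}
If some play has cost $c$, there is a separable set of weight at least
$\omega(P)-c$.
\end{lemma}
\begin{proof}
We follow the play and maintain a set $S$ that contains the deleted items and
weighs at most the cost paid so far. We also maintain a valid timing of
$P\setminus S$ in which two items have equal times exactly when they are in
the same block. At the start, (H1) provides one. In this proof ``live'' means
disjoint from $S$. This can only remove live rows and columns, so the
conditions of the moves remain true. Since only order types matter and
$K\ge3n$, we may respace the times before each move. Delete needs no argument.

\case{Peel.} Let $i$ have time $j$, with $j-1$ and $j+1$ unused. By (H2),
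$w_i$ is monotone. Move $i$ to one of $j\pm1$ so that its width does not grow.
All live columns remain valid, and all live rows keep their order types.

\case{Split.} Let $Q$ have time $j$, with $j\pm1$ unused, and let $Q_1$ be its
left part. No column meets both parts, so moving $Q_1$ to $j\pm1$ preserves
the order types of columns. If no live row meets $Q_1$, either choice works.
Otherwise let $\alpha(s)$ be the largest length of a live horizontal path from
$\cL$ to $X$ when $Q_1$ has time $s$. Comparisons between values of $\alpha$
are determined by tests. So $\alpha(j-1)>\alpha(j)$ implies
$\alpha(j)>\alpha(j+1)$, and we can move $Q_1$ without increasing $\alpha$. A
live row meeting $Q_1$ contains $X$. Its part after $X$ has length at most
$1-\alpha(j)$, since this part extends every live path from $\cL$ to $X$ to a
live row. Hence the row remains valid.

\case{Halve.} First peel the items of $Q$ that are on no live row. Let $J$ be
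an interval of $n$ times that contains the time of $Q$ and no other time in
use. For $i\in Q$ and $s\in J$, let $\alpha_i(s)$ be the largest length of a
live horizontal path from $\cL$ to $i$ when all of $Q$ has time $s$. Define
$\beta_i(s)$ in the same way for paths from $i$ to $\cR$. Both include $i$
itself. By validity,
\begin{equation}\label{eq:ab}
\alpha_i(s)+\beta_i(s)-l_i(s)\le1.
\end{equation}
By (H2), each $\alpha_i$ and each $\beta_i$ is constant or strictly monotone
on $J$.

Call $i\in Q\setminus C$ a {\em left item} if it precedes some item of $C$
under $\prec$, and a {\em right item} otherwise. Let $E_1$ consist of the left
items with $\alpha_i$ strictly decreasing and the right items with $\beta_i$
strictly increasing. Define $E_2$ with ``increasing'' and ``decreasing''
exchanged. The two sets are disjoint, and reversing time exchanges them. So we
may assume $\omega(E_1)\le\frac12\omega(Q\setminus C)$. Add $E_1$ to $S$.

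{\em Any times in $J$ that increase along $\prec$ on $Q\setminus E_1$ make all
live rows valid.} To see this, let a live row meet $Q$ in
$q_1\prec\dots\prec q_m$, with times $s_1<\dots<s_m$. Left items come first,
then at most one item of $C$, then right items. So there is $b$ such that
$q_a$ is a left item for $a<b$ and a right item for $a>b$. For $a<b$ we have
$\alpha_{q_a}(s_a)\le\alpha_{q_a}(s_{a+1})$. By induction on $a\le b$, the row
up to $q_a$ therefore has length at most $\alpha_{q_a}(s_a)$. Symmetrically,
the row from $q_b$ on has length at most $\beta_{q_b}(s_b)$. Now apply
(\ref{eq:ab}) to $q_b$.

{\em Some such choice of distinct times makes all live columns valid.} Put
$Q'=Q\setminus E_1$ at the last time of $J$. While $|Q'|>1$, we will move a
$\prec$-minimal item of $Q'$ to the first unused time $s$ of $J$ and remove it
from $Q'$, keeping all live columns valid. We must show that such an item
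exists.

Call a vector of widths {\em feasible} if its sum on each live column is at
most 1. The current vector $w$ is feasible. So is the vector $w'$ obtained by
moving all of $Q'$ to $s$, since the order type is the same. Let $U$ be the
set of minimal items of $Q'$. If $w'_u\le w_u$ for some $u\in U$, move $u$.
Otherwise, take a coordinatewise maximal feasible vector $g$ with
$w\le g\le w'$ on $U$ and $g=w$ elsewhere. If $g_u=w'_u$ for some $u\in U$,
move $u$.

Suppose instead that $g_u<w'_u$ for all $u\in U$. By maximality, each $u\in U$
lies in a live column $V_u$ with $g(V_u)=1$. Among the live columns that meet
$Q'$ and have $g$-sum 1, let $V$ have the least area to its left. If
$V\cap Q'\subseteq U$, then $w'(V)>g(V)=1$, which is false. So $u\prec v$ for
some $u\in U$ and $v\in V\cap Q'$. Then $V$ passes to the right of $u$. By
Lemma~\ref{lem:uncross}, $V\wedge V_u$ and $V\vee V_u$ are live columns whose
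$g$-sums add up to 2, so both sums are 1. But $V\wedge V_u$ contains $u$ and
has less area to its left than $V$, a contradiction.

At the end of the play, the timing of $P\setminus S$ is valid and injective.
\end{proof}

It remains to find a cheap play. In the next two lemmas we assume that
\begin{itemize}
\item[$(*)$] no item touches two opposite walls, and every play costs at least 1.
\end{itemize}
Let $\cC=(\cL\cup\cR)\cap(\cT\cup\cB)$ be the set of corner items, and put
\[
N=\omega(P),\quad \kappa=\omega(\cC),\quad
\sigma=\omega((\cL\cup\cR)\setminus\cC),\quad
\tau=\omega((\cT\cup\cB)\setminus\cC).
\]
Our aim is $N\ge10/3$. If we delete a set that meets every row, or every
column, all other items can be peeled. In particular,
\begin{equation}\label{eq:walls}
\omega(\cL),\ \omega(\cR),\ \omega(\cT),\ \omega(\cB)\ \ge1.
\end{equation}

\begin{lemma}\label{lem:frame}
If there is no 2-row, then $N\ge3+\tau/2$. If there is no 2-column, then
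$N\ge3+\sigma/2$.
\end{lemma}
\begin{proof}
By symmetry we prove the first claim, and assume that
$\cT^\circ=\cT\setminus\cC$ weighs at least $\tau/2$. Delete everything
outside $\cL\cup\cR\cup\cT^\circ$. By (\ref{eq:walls}), this costs at most
$N-2-\tau/2$. It suffices to finish the play for free.

The inner items of a live row form a nonempty interval of the chain
$\cT^\circ$. Suppose that two of these intervals are disjoint. Let $i_1$ be
the last item of the left interval, followed in its row by $j_1\in\cR$. Let
$i_2$ be the first item of the right interval, preceded in its row by
$j_2\in\cL$. Then $j_1$ passes under $i_2$, and $j_2$ passes under $i_1$.
Hence
\[
\bt(i_1)\le\tp(j_1)\le\bt(i_2)\le\tp(j_2)\le\bt(i_1).
\]
So $j_1$ and $j_2$ have the same top, which forces $j_2\prec j_1$. As
$\rt(j_2)=\lf(i_2)\ge\rt(i_1)=\lf(j_1)$, they form a 2-row, a contradiction.
Thus the intervals intersect pairwise. If there is a live row at all, some
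$X\in\cT^\circ$ therefore lies on all of them.

Peel the items on no live row. The remaining items share no column with $X$,
so we can peel $X$ and split at $X$. The left block is contained in
$\cL\cup\cT^\circ$, and any such block $Q$ has an item that can be peeled.
This is clear if $Q\subseteq\cL$. Otherwise let $u$ be the rightmost item of
$Q\cap\cT^\circ$. If all items of $Q\cap\cL$ precede $u$ under $\prec$, then
$u$ shares no column with another item of $Q$. If one of them does not, it
shares no row with another item of $Q$. The right block is symmetric.
\end{proof}

For $X\in\cL\cup\cR$, let $\Row(X)$ be the set of other items on those rows
through $X$ that have at least three items. Let $\Up(X)$ and $\Down(X)$ be the
sets of items above and below $X$ on columns through $X$. These three sets are
disjoint. A set $G$ {\em suits} $X$ if it meets each of them in a chain. For
$X\in\cL$, the three sets avoid $\cL$, $\cB$ and $\cT$, respectively. This
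gives the following facts and their mirror images.
\begin{itemize}
\item[(S1)] $\cC$ suits $X$.
\item[(S2)] $\cL\cup\cR$ suits $X$ if no column through $X$ meets $\cR$.
\item[(S3)] $\cT\cup\cB$ suits $X$ if $X\in\cT$ and $\Row(X)$ avoids $\cB$.
\end{itemize}

\begin{lemma}\label{lem:corner}
(a) $N\ge4-\max\{\sigma,\tau\}$.

\noindent(b) If $\cT\cup\cB$ suits every corner item, then $N\ge4-\sigma$.

\noindent(c) If a 2-row $(X,Y)$ meets every column, then $N\ge4-\sigma$. If in
addition $\cL\cup\cR$ suits $X$ or $Y$, then $N\ge4-\sigma/2$.
\end{lemma}
\begin{proof}
Let $X\in\cL$, let $G$ suit $X$, and let $H\ni X$ be a set that meets every
column. We describe two plays.

In the first, delete $\cL\setminus\{X\}$. Peel the items on no live row, then
$X$, and then the items whose only live row is a 2-row. What remains lies in
$\Row(X)$. Halve it, sparing its items in $G$.

In the second, delete $H\setminus\{X\}$. Peel the items on no live column,
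peel $X$, and split vertically at $X$. The two blocks lie in $\Up(X)$ and
$\Down(X)$. Halve both, sparing their items in $G$.

The Halve moves of the two plays together cost at most $\frac12(N-\omega(G))$.
Each play costs at least 1, so
\begin{equation}\label{eq:two}
N\ge4+\omega(G)-2\omega(\cL\setminus\{X\})-2\omega(H\setminus\{X\}).
\end{equation}

(a), (b). Suppose that there is a top left corner item $X$. At least one of
(S2) and (S3) applies to it. Otherwise there would be $i\in\cR$ below $X$ and
$j\in\cB$ with $X\prec j$. These items are distinct, and because of the walls
they touch, either $j\prec i$ or $j$ is below $i$. The first gives $X\prec i$
and the second puts $j$ below $X$, and both are impossible. So (\ref{eq:two})
with $H=\cT$ gives
\[
N\ge4+\omega(G)-2\omega(\cL\setminus\cT)-2\omega(\cT\setminus\cL)
\]
for $G=\cL\cup\cR$ or $G=\cT\cup\cB$. If the corner is empty, this holds for
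both sets by (\ref{eq:walls}). Add these inequalities over the four corners,
and let $k$ of them use $\cL\cup\cR$. We get
\[
4N\ge16+4\kappa+k\sigma+(4-k)\tau-4(\kappa+\sigma+\tau)=16-(4-k)\sigma-k\tau.
\]
This proves (a). In (b) we can take $k=0$.

(c). Take $H=\{X,Y\}$, and add (\ref{eq:two}) for $X$ to its mirror image for
$Y$. If $G_X$ suits $X$ and $G_Y$ suits $Y$, the result is
\[
2N\ge8+\omega(G_X)+\omega(G_Y)-2(\kappa+\sigma).
\]
By (S1) both sets can be $\cC$, of weight $\kappa$. Under the additional
assumption, one of them can have weight $\kappa+\sigma$.
\end{proof}

\begin{lemma}\label{lem:game}
Every weighted drawing has a play of cost at most $\frac3{10}\omega(P)$.
\end{lemma}
\begin{proof}
We use induction on $|P|$. Suppose that an item touches two opposite walls,
say the left and the right one. It lies on every column and shares no row with
another item. Peel it and split vertically at it. After scaling, each of the
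two blocks is a drawing in the rectangle above or below this item. A row or
column of $P$ that meets such a block meets it in a row or column of the
smaller drawing. So the plays given by induction are legal in $P$, and we are
done.

Now suppose that there is no such item. If some play is free, we are done.
Otherwise scale the weights so that the cheapest play costs 1. Then $(*)$
holds, and we must show $N\ge10/3$. Up to symmetry there are four cases.

\case{Case 1. There is no 2-row and no 2-column.} With
$m=\max\{\sigma,\tau\}$, Lemmas~\ref{lem:frame} and~\ref{lem:corner}(a) give
$2N\ge6+m$ and $N\ge4-m$. Hence $3N\ge10$.

\case{Case 2. There is a 2-row $(X,Y)$, but no 2-column.}
Lemma~\ref{lem:frame} gives $2N\ge6+\sigma$, so it suffices to prove
$N\ge4-\sigma$. If $(X,Y)$ meets every column, this is
Lemma~\ref{lem:corner}(c). Otherwise take the point $p$ of
Lemma~\ref{lem:cross}. The horizontal line through $p$ is covered by an edge
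of $X$ and an edge of $Y$, so no item crosses it. Two horizontally linked
items on opposite sides of this line have a common corner on it, which can
only be $p$. They must be $X$ and $Y$, because the other diagonal pair at $p$
is linked vertically. Thus no row except $(X,Y)$ meets both $\cT$ and $\cB$.
By (S3), Lemma~\ref{lem:corner}(b) applies.

\case{Case 3. A 2-row and a 2-column have a common item.} This item is in a
corner. We may assume that it is the top left item $X$, with row $(X,Y)$ and
column $(X,Y')$. Let $p=(a,c)$ be the bottom right corner of $X$. There is at
most one item with bottom left corner $p$, and at most one with top right
corner $p$. After reflecting, if necessary, in the diagonal through the top
left corner of the square, we may assume that
\begin{itemize}
\item[$(**)$] no vertical link joins two such items.
\end{itemize}
By Lemma~\ref{lem:cross}, the row $(X,Y)$ then meets every column.

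We claim that $\cL\cup\cR$ suits $Y$ or $X$. If it does not suit $Y$, then by
(S2) some column $V$ through $Y$ contains an item $i\in\cL$. This column
avoids $X$, so $\tp(i)\le c$. Let $u$ and $v$ be the items of $V$ immediately
above and below level $c$, possibly equal. We have $\lf(u)\ge a$. If
$\rt(v)\le a$, then $u$ and $v$ violate $(**)$. Hence
$\rt(v)>a\ge\lf(Y')$. The vertical range of $Y'$ is $[0,c]$. If $Y'\notin V$,
then $V$ would stay to the left of $Y'$ because of $i$, contrary to the last
inequality. So $Y'\in V$, and therefore $i=v=Y'$. Thus $Y'$ reaches from the
left wall to beyond $x=a$, and $(X,Y')$ is the only column through $X$. It
avoids $\cR$, so (S2) proves the claim.

Lemma~\ref{lem:corner}(c) now gives $2N\ge8-\sigma$. Also
$N\ge\omega(\cT)+\omega(\cB)+\sigma\ge2+\sigma$. Hence $3N\ge10$.

\case{Case 4. There are a 2-row $(X,Y)$ and a 2-column $(X',Y')$, and Case 3
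does not apply.} By Lemma~\ref{lem:cross}, the four items occupy the four
quadrants at a point $(a,c)$. We may assume that $X$ is in the lower left
quadrant, $Y$ in the upper right, $X'$ in the upper left and $Y'$ in the lower
right. We have $X\notin\cB$, since otherwise $(X',X)$ would be a 2-column and
Case 3 would apply. By Lemma~\ref{lem:cross}, every column other than
$(X',Y')$ contains $X$ or $Y$. A column through $X$ continues into the
rectangle $[0,a]\times[0,\bt(X)]$, which is closed off on the right by $Y'$.

Delete $Y$ and all items in this rectangle. Only the column $(X',Y')$ is still
live. Peel the items outside it, and then $X'$, which shares no row with $Y'$.
This ends the play, so the deleted set weighs at least 1. By symmetry, the
same holds for $X$ together with the items in $[a,1]\times[\tp(Y),1]$, for
$Y'$ with the items in $[0,\lf(X')]\times[c,1]$, and for $X'$ with the items
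in $[\rt(Y'),1]\times[0,c]$. The four sets are disjoint, so $N\ge4$.
\end{proof}

Lemmas~\ref{lem:sound} and~\ref{lem:game} prove Lemma~\ref{lem:key}.

\section{New upper bounds for 2D and 3D bin packing}

For 2BP we need the {\em configuration LP}. It has a variable $y_C\ge0$ for
each set $C$ of input rectangles that fits into one bin, and it minimizes
$\sum_Cy_C$ subject to $\sum_{C\ni R}y_C\ge1$ for every rectangle $R$. For
fixed $\eps$, a feasible solution within a factor $1+\eps$ of its optimum can
be computed in polynomial time \cite{BCJPS09}.

\begin{theorem}
For every $\eps>0$, 2BP has a deterministic polynomial-time algorithm with
asymptotic worst-case ratio at most $1+\ln(10/7)+\eps$.
\end{theorem}
\begin{proof}
Let $b$ be the optimal number of bins. Give each rectangle height 1, obtaining
a list $I$ with $\OPT(I)\le b$. Conversely, a strip packing of such boxes with
height $H$ yields at most $H$ bins: put a box occupying the heights $(z,z+1]$
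into the bin numbered by the integer in this interval.

Run Steps 1 and 2 of 3PSP to get patterns and a solution $(x,\xi,u)$. Compute
a solution of the configuration LP with value $y\le(1+\eps)b$. Draw
$k=\lceil y\ln\rho\rceil$ sets independently, each equal to $C$ with
probability $y_C/y$, and pack them into $k$ bins. Let $I'$ be the list of
uncovered boxes. A box is in $I'$ with probability at most
$(1-1/y)^k\le1/\rho$.

For a slot $s$ of $\pi$, the remaining load
$F_s=\sum_{R\in I'}\xi_{s,R}/r(s,R)$ has mean at most $x_\pi/\rho$. If $s$
accepts $R$, then $1/r(s,R)\le\area(R)/\gamma^2$. So changing one draw changes
$F_s$ by at most $\gamma^{-2}$, and the Efron--Stein inequality gives
$\mathrm{Var}\,F_s\le k\gamma^{-4}$. Put $q=\lceil\sqrt k\rceil$. With the
same patterns and the same $\delta$, program (\ref{eq:lp}) for $I'$ has value
at most
\[
\Phi=\sum_\pi\frac{x_\pi}{\rho}
+\sum_s\Bigl(q+\frac{(F_s-\mathbb EF_s)^2}{q}\Bigr)
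+8\sum_{R\in I'}u_R\vol(R),
\]
because $|t|\le q+t^2/q$ for all $t$. We have
$\mathbb E\Phi\le\lin(I)/\rho+O_\eps(\sqrt k)$.

Conditional expectations of $\Phi$ involve only the probabilities that one or
two given boxes stay uncovered, and these are easy to compute. Fixing the
draws one at a time, we find an outcome with $\Phi\le\mathbb E\Phi$. Pack $I'$
by Steps 3 and 4 from a basic optimal solution of its program. By
Lemma~\ref{lem:levels} and (\ref{eq:lin}), the total number of bins is at most
$(\ln\rho+1+O(\eps))b+O_\eps(\sqrt b)$. Finally rescale $\eps$.
\end{proof}

For 3BP we need the Harmonic algorithm \cite{LL85}. For an integer $k\ge3$,
let $f_k(x)=1/t$ if $x\in(\frac1{t+1},\frac1t]$ with $1\le t<k$, and
$f_k(x)=kx/(k-1)$ if $x\le1/k$. This function is non-decreasing, and
$x\le f_k(x)\le1$. The algorithm packs any numbers $x_i\in(0,1]$ into at most
$\sum f_k(x_i)+k$ unit bins. Moreover, $\sum x_i\le1$ implies
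$\sum f_k(x_i)\le T_k$, where $T_k\to T_\infty$.

\begin{theorem}
For every $\eps>0$, 3BP has a deterministic polynomial-time algorithm with
asymptotic worst-case ratio at most $\frac{10}{7}T_\infty+\eps$.
\end{theorem}
\begin{proof}
Let $b$ be the optimal number of cubes, and obtain $I^*$ from $I$ by replacing
each height $h$ by $f_k(h)$. In one cube, boxes with disjoint height ranges
have total new height at most $T_k$. Place each box at the largest total new
height of such a sequence lying entirely lower than it. This packs the content
of the cube within height $T_k$, so $\OPT(I^*)\le T_kb$.

Run Steps 1--3 on $I^*$ and then restore the heights. As $f_k$ is monotone, a
level of true height $h$ had height $f_k(h)$. By Lemma~\ref{lem:levels}, the
Harmonic algorithm divides the levels of each slot of $\pi$ into at most
$x_\pi/(1-3\eps)+1+k$ stacks of height at most 1. A cube holds one stack from
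every slot of $\pi$.

Pack the unassigned boxes, of volume $v$, by Lemma~\ref{lem:vol}(b), and cut
that strip at integer heights. The boxes cut by one plane fit into one more
cube, so $8v+O(1)$ cubes suffice. In total we use at most
$\lin(I^*)/(1-3\eps)+O_\eps(k)$ cubes. Apply (\ref{eq:lin}), take $k$ large
and rescale $\eps$.
\end{proof}

\section{Conclusions}

Grouping whole cross-sections gives the asymptotic ratio $10/7+\eps$ for 3D
strip packing, and better ratios for 2D and 3D bin packing. The constant $M$
comes from compactness and Ramsey's theorem, so the algorithms are of
theoretical interest only.

The number $10/7$ enters only through Lemma~\ref{lem:key}, and a larger
fraction there would improve all three theorems. We do not know whether $7/10$
can be replaced by $3/4$. That would give the ratio $4/3$, which Bansal and
Khan \cite{BK14} showed to be a barrier for 2BP algorithms that round the
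large items to a constant number of types.

\begin{thebibliography}{99}\small
\bibitem{BCJPS09} N. Bansal, A. Caprara, K. Jansen, L. Pr\"adel and M. Sviridenko. A structural lemma in 2-dimensional packing, and its implications on approximability. ISAAC 2009.
\bibitem{BCS09} N. Bansal, A. Caprara and M. Sviridenko. A new approximation method for set covering problems, with applications to multidimensional bin packing. {\em SIAM J. Comput.} 39, 2009.
\bibitem{BCKS06} N. Bansal, J. Correa, C. Kenyon and M. Sviridenko. Bin packing in multiple dimensions: inapproximability results and approximation schemes. {\em Math. Oper. Res.} 31, 2006.
\bibitem{BHISZ13} N. Bansal, X. Han, K. Iwama, M. Sviridenko and G. Zhang. A harmonic algorithm for the 3D strip packing problem. {\em SIAM J. Comput.} 42, 2013.
\bibitem{BK14} N. Bansal and A. Khan. Improved approximation algorithm for two-dimensional bin packing. SODA 2014.
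\bibitem{BV98} I. B\'ar\'any and P. Valtr. A positive fraction Erd\H{o}s--Szekeres theorem. {\em Discrete Comput. Geom.} 19, 1998.
\bibitem{BM14} B. Bukh and J. Matou\v{s}ek. Erd\H{o}s--Szekeres-type statements: Ramsey function and decidability in dimension 1. {\em Duke Math. J.} 163, 2014.
\bibitem{Cap08} A. Caprara. Packing $d$-dimensional bins in $d$ stages. {\em Math. Oper. Res.} 33, 2008.
\bibitem{CGJT80} E. Coffman, M. Garey, D. Johnson and R. Tarjan. Performance bounds for level-oriented two-dimensional packing algorithms. {\em SIAM J. Comput.} 9, 1980.
\bibitem{VL81} W. Fernandez de la Vega and G. Lueker. Bin packing can be solved within $1+\eps$ in linear time. {\em Combinatorica} 1, 1981.
\bibitem{HIZ06} X. Han, K. Iwama and G. Zhang. New upper bounds on the approximability of 3D strip packing. arXiv:cs/0607100, 2006.
\bibitem{JP14} K. Jansen and L. Pr\"adel. A new asymptotic approximation algorithm for 3-dimensional strip packing. SOFSEM 2014.
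\bibitem{JP16} K. Jansen and L. Pr\"adel. New approximability results for two-dimensional bin packing. SODA 2013; {\em Algorithmica} 74, 2016.
\bibitem{JS06} K. Jansen and R. Solis-Oba. An asymptotic approximation algorithm for 3D-strip packing. SODA 2006.
\bibitem{KKR25} D. Kar, A. Khan and M. Rau. Improved approximation algorithms for three-dimensional bin packing. ICALP 2025; arXiv:2503.08863.
\bibitem{KKRSV26} D. Kar, A. Khan, M. Rau, A.-B. Str\"omberg and A. Vesterlund. A tight 2-approximation for demand bin packing. arXiv:2612.13077, 2026.
\bibitem{KR00} C. Kenyon and E. R\'emila. A near-optimal solution to a two-dimensional cutting stock problem. {\em Math. Oper. Res.} 25, 2000.
\bibitem{KS21} A. Khan and E. Sharma. Tight approximation algorithms for geometric bin packing with skewed items. arXiv:2105.02827, 2021.
\bibitem{LL85} C. C. Lee and D. T. Lee. A simple on-line bin-packing algorithm. {\em J. ACM} 32, 1985.
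\bibitem{LC90} K. Li and K.-H. Cheng. On three-dimensional packing. {\em SIAM J. Comput.} 19, 1990.
\bibitem{MFNK96} H. Murata, K. Fujiyoshi, S. Nakatake and Y. Kajitani. VLSI module placement based on rectangle-packing by the sequence-pair. {\em IEEE Trans. Computer-Aided Design} 15, 1996.
\end{thebibliography}

\newpage
\begin{center}{\bf Appendix}\end{center}

\begin{proof}[\bf Proof of Lemma~\ref{lem:slots}]
Cut an optimal packing at the bottom and the top of every box. In each layer,
the bases form a packing of the unit square. For one layer we construct a
random pattern, with finitely many outcomes, and fill it to height 1. The
expected supplies $c_R$ to the boxes of the layer will satisfy
\begin{equation}\label{eq:layer}
\sum_R\area(R)\max\{0,1-c_R\}\le4\eps.
\end{equation}
Scaling each outcome by its probability and by the thickness of the layer, and
summing over the layers, then proves the lemma. Below, ``bounded'' means
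bounded in terms of $\eps$ and $\delta$.

\para{Grouping.} We apply linear grouping, as in \cite{KR00}, to the long
bases. Their total width is at most $1/\delta$. Stack them by non-increasing
length and slice the stack horizontally into groups of width $\eps$, the last
one possibly narrower. Discard the first group, whose area is at most $\eps$.
Raise the lengths in every other group to the least length in the preceding
group, and slice it into the space that group occupied. Call the big bases and
the long slices {\em bars}. The bars have a bounded number of lengths, and
each is an input length greater than $\delta$.

\para{Discretizing.} By Dirichlet's theorem on simultaneous approximation,
there is a bounded integer $q\ge1$ such that, for every bar length $l$, the
number $ql$ is within $\eps\delta$ of an integer $p(l)$. As $ql>\delta$, we
have $p(l)\ge1$. Choose $\zeta$ uniformly from $[0,1)$ and put
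$\varphi(x)=\lfloor qx+\zeta\rfloor$. A rectangle with horizontal range
$[x,x+l]$ {\em owns} the indices $\varphi(x)+1,\dots,\varphi(x+l)$ in
$\{1,\dots,q\}$. Their number is $\lfloor ql\rfloor$ or $\lceil ql\rceil$,
with mean $ql$.

Keep a bar only if it owns exactly $p(l)$ indices. This has probability at
least $1-\eps$. Replace each wide or small base by one {\em sliver} for each
index that it owns. A sliver has length $(1-\eps)/q$ and the vertical range of
its base. Pieces with overlapping vertical ranges own disjoint intervals of
indices, in their original left-to-right order. Keep this order and the
vertical positions, and push all pieces as far left as possible.

The pieces fit into the square. Consider a left-to-right sequence of pieces in
which consecutive vertical ranges overlap. Its bars had disjoint horizontal
ranges, so they have total length at most 1 and there are at most $1/\delta$
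of them. If the sequence also contains a sliver, then counting indices bounds
its length by $(q+\eps\delta/\delta-\eps)/q=1$. Every horizontal coordinate is
now a sum of at most $1/\delta$ bar lengths and at most $q$ sliver lengths. So
only a bounded number of coordinates occur.

\para{Forming slots.} There are at most $1/\delta^2$ big bars and at most
$q/\delta$ wide slivers. Make each of them a slot devoted to its own box. The
horizontal lines through their edges cut the square into a bounded number of
bands. Cut each band further at the horizontal edges of all other pieces. Each
resulting strip has a {\em signature}, which lists the horizontal ranges and
classes of its long and small pieces. The number of signatures is bounded.
Reorder the strips within each band so that equal signatures are adjacent, and
merge corresponding pieces into slots. Divide the unit height of each such
slot among the boxes in proportion to the widths of their pieces in it. The
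total number of slots is bounded, and we let $n_0$ be such a bound.

A big or long box is supplied with the fraction of its width that was kept. A
wide or small box is supplied with the total length of its slivers divided by
its own length, which has mean $1-\eps$. Together with the discarded group,
this makes the left side of (\ref{eq:layer}) at most $2\eps$.

\para{Rounding.} In each direction in which its class is short, round the side
of a slot down to a multiple of $\gamma$, and remove slots that vanish. All
other sides are input sides greater than $\delta\ge\gamma$, so we now have a
pattern. Each product $r(s,R)\area(R)$ falls by at most $2\gamma$. The left
side of (\ref{eq:layer}) therefore grows by at most $2\gamma n_0\le2\eps$.
\end{proof}

\end{document}
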